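\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lip}{\mathrm{Lip}}
\numberwithin{equation}{section}

\title{Lipschitz approximation of metric space valued Sobolev maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Bethuel's density theorem to Sobolev maps with values in metric spaces. We also show that Lipschitz maps into the Heisenberg group $\HH^m$ are not dense in $W^{1,p}$ for any $p<m+1$ if the domain has dimension greater than $m$. For $\HH^1$ this is the only case in which density fails.
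\end{abstract}

\maketitle

\section{Introduction}
\subsection{Objective}
Let $\Omega\subset\R^n$ be a ball, $X$ a closed Riemannian manifold and $1\le p<n$. By a theorem of Bethuel \cite{Bet}, smooth maps are dense in $W^{1,p}(\Omega;X)$ if and only if $\pi_{\lfloor p\rfloor}(X)=0$. See also Hang and Lin \cite{HL}, who treated general domains. Heinonen, Koskela, Shanmugalingam and Tyson \cite[Remark~6.9]{HKST01} asked what remains of this for metric spaces, with Lipschitz maps in place of smooth ones.

Several papers on this question measure the error in the norm that comes from the Kuratowski embedding of $X$. Creutz and Evseev \cite{CE} showed that this norm has to be defined through weak* derivatives, and we work in their space $W^{1,p}_*(\Omega;X)$. Haj{\l}asz \cite{Haj09} proved density for finite Lipschitz polyhedra with $\pi_1=\dots=\pi_{\lfloor p\rfloor}=0$. Counterexamples at the exponent $p=n$ appear in \cite{Haj07,Haj11,HS}. For the Heisenberg group $\HH^m$, DeJarnette, Haj{\l}asz, Lukyanenko and Tyson \cite{DHLT} proved density for $n\le m$, and failure of density for $n>m$ and $m\le p<m+1$; see also \cite{HST}. Since $\pi^{\Lip}_k(\HH^m)=0$ for $k<m$, Bethuel's theorem suggests density in the range $p<m$, which was left open.

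Our objective is to find out which part of Bethuel's theorem survives. For non-integer $p$ and approximation with bounded energy, his condition suffices for every complete target. For approximation in norm one needs in addition some control of small spheres of \emph{high} dimension. The Heisenberg groups lack this control, and the expected density for $p<m$ is false.

\subsection{Definitions and main results}
Let $X$ be a complete separable metric space and $\kappa\colon X\to\ell^\infty$ a Kuratowski embedding. Following \cite{CE}, a map $u\colon\Omega\to X$ lies in $W^{1,p}_*(\Omega;X)$ if $f=\kappa\circ u$ lies in $L^p(\Omega;\ell^\infty)$ and has weak* partial derivatives with $|\nabla f|=(\sum_j\|\partial_jf\|^2)^{1/2}\in L^p(\Omega)$. We write $|\nabla u|=|\nabla f|$. Density refers to the norm $\|f\|_{L^p}+\|\nabla f\|_{L^p}$. As a set, $W^{1,p}_*(\Omega;X)$ is the usual Reshetnyak--Sobolev space \cite{CE}.

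\begin{defn}
The space $X$ \emph{fills small $j$-spheres} if there are $C,r_0>0$ such that every $L$-Lipschitz map $S^j\to X$ with $L\le r_0$ has a $CL$-Lipschitz extension to the ball $B^{j+1}$. We write $\pi_k^{\Lip}(X)=0$ if every Lipschitz map $S^k\to X$ has some Lipschitz extension to $B^{k+1}$. No bound is required here.
\end{defn}

\begin{thm}\label{thm:norm}
Let $\Omega\subset\R^n$ be a bounded convex domain, $1<p<n$ and $k=\lfloor p\rfloor$.
\begin{enumerate}[(i)]
\item Assume that $X$ fills small $j$-spheres for all integers $j$ with $p-1\le j\le n-1$. If $\pi_k^{\Lip}(X)=0$, then Lipschitz maps are dense in $W^{1,p}_*(\Omega;X)$.
\item Assume that $X$ fills small $j$-spheres for $0\le j\le k$. If Lipschitz maps are dense in $W^{1,p}_*(\Omega;X)$, then $\pi_k^{\Lip}(X)=0$.
\end{enumerate}
\end{thm}

So Bethuel's criterion holds verbatim for targets that fill small spheres of all dimensions. These include compact Lipschitz neighbourhood retracts of Banach spaces and complete CAT$(\kappa)$ spaces. Part (i) assumes nothing in dimensions below $p-1$, where $X$ may be arbitrarily wild. The approximations agree with $u$ outside sets of small measure and small energy. Hence they converge for any other isometric embedding as well.

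\begin{thm}\label{thm:weak}
Let $\Omega,p,k$ be as above with $p\notin\mathbb N$, and let $X$ be any complete separable metric space with $\pi_k^{\Lip}(X)=0$. Then for every $u\in W^{1,p}_*(\Omega;X)$ there are Lipschitz maps $u_i\colon\Omega\to X$ with $u_i\to u$ in $L^p$ and
\[
\limsup_{i\to\infty}\int_\Omega|\nabla u_i|^p\le C(\Omega,p)\int_\Omega|\nabla u|^p.
\]
If $X$ fills small $j$-spheres for $0\le j\le k$, the condition $\pi_k^{\Lip}(X)=0$ is also necessary.
\end{thm}

For manifold targets and $p\notin\mathbb N$, the conclusions of Theorems~\ref{thm:norm}(i) and~\ref{thm:weak} are equivalent. For metric targets they are not.

\begin{thm}\label{thm:heis}
Let $\Omega\subset\R^n$ be a bounded convex domain, and let $\HH^m$ carry the Carnot--Carath\'eodory metric.
\begin{enumerate}[(i)]
\item If $n>m$ and $1\le p<m+1$, then Lipschitz maps are not dense in $W^{1,p}_*(\Omega;\HH^m)$.
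\item If $n\ge2$ and $1\le p<\infty$, then Lipschitz maps are dense in $W^{1,p}_*(\Omega;\HH^1)$ if and only if $p\ge2$.
\end{enumerate}
\end{thm}

The group $\HH^m$ fills spheres of dimension less than $m$ \cite{WY10}. For $1<p<m$ and $n=m+1$ it therefore meets every hypothesis of Theorem~\ref{thm:norm}(i) except the one for $j=n-1$. For $m\ge 2$ and $p\ge m+1$, our theorems give only sufficient conditions. We do not treat the additional obstructions of \cite{HL} that arise from the topology of the domain.

Theorems~\ref{thm:norm} and~\ref{thm:weak} rest on a result about weights. For $s>1$, an \emph{$s$-weight} is a lower semicontinuous function $\rho\colon\R^n\to(0,\infty]$, with $0<\inf\rho<\infty$, such that for some $A$
\begin{equation}\label{eq:A1}
\fint_B\rho^s\le A\inf_B\rho^s\qquad\text{for all balls }B.
\end{equation}
Let $d_\rho(y,y')\in[0,\infty]$ be the infimum of $\int_\gamma\rho$ over all rectifiable curves from $y$ to $y'$.

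\begin{thm}\label{thm:weight}
Let $\rho$ be an $s$-weight and let $l$ be an integer with $1\le l<s$. Then every $L$-Lipschitz map $S^{l-1}\to(\R^n,d_\rho)$ has a $CL$-Lipschitz extension to $B^l$, where $C=C(n,s,A)$.
\end{thm}

Every Sobolev map is Lipschitz with respect to such a metric $d_\rho$. So spheres of low dimension can be filled in the domain, before the map is applied.

\subsection{Organization}
Section~\ref{sec:2} collects facts about Whitney complexes and weights. In Section~\ref{sec:3} we prove Theorem~\ref{thm:weight}. Section~\ref{sec:4} contains the proofs of Theorems~\ref{thm:norm} and~\ref{thm:weak}, and Section~\ref{sec:5} that of Theorem~\ref{thm:heis}.

\subsection{Remarks on earlier ideas}
Radial extension from a generic skeleton, followed by removal of the singularities, goes back to \cite{Bet,Haj94,HL}. Filling a sphere by a ball with holes is used in \cite{LWY,WY21} to construct H\"older maps. The duality argument of Lemma~\ref{lem:div} is modelled on \cite{Uy}, and planar versions of Lemma~\ref{lem:expand} can be found in \cite{FK}. The rigidity of the Kuratowski norm in Lemma~\ref{lem:kur} was observed in \cite{Haj11,DHLT}. Proposition~\ref{prop:tree} adapts to Sobolev maps the tree factorization of \cite{WY14}.

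\section{Whitney complexes and weights}\label{sec:2}
\subsection{Whitney complexes}\label{sec:whitney}
Let $\ell\colon\R^d\to[0,\infty)$ be bounded and $1$-Lipschitz. The maximal closed dyadic cubes $W$ with $4\diam W\le\min_W\ell$ tile $\{\ell>0\}$. On each of them $\ell\le10\diam W$, and touching cubes have comparable size. The relatively open faces that meet no smaller cube of the tiling form a cell decomposition, the \emph{Whitney complex} of $\ell$. The same holds after every cube is cut into $N^d$ equal cubes, with $N$ a power of $2$. The following discussion also applies to uniform grids.

The boundary of a cell consists of boundedly many cells of comparable size. Suppose that a map is given on the vertices, and that its values on each cube $W$ have diameter at most $L_W\diam W$. If $j$-spheres in the target can be filled with a linear bound for $j<l$, then induction over the skeleta extends the map to the $l$-skeleton. The extension is $CL_W$-Lipschitz on the part lying in $W$. Fillings of small spheres suffice on those cubes for which $L_W\diam W$ is small.

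\subsection{The weight of a Sobolev map}
Let $\rho$ be an $s$-weight. By \eqref{eq:A1}, the infima of $\rho$ over two intersecting balls of comparable radii are comparable. Moreover $M\rho\le C\rho$, where $M$ is the uncentered maximal operator. Averaging over paths made of two segments therefore gives
\begin{equation}\label{eq:haj}
d_\rho(y,y')\le C|y-y'|\,(\rho(y)+\rho(y')).
\end{equation}

\begin{lem}\label{lem:weight}
Let $1<s<p$ and let $u\in W^{1,p}_*((0,1)^n;X)$ be non-constant. Extend $u$ to $\R^n$ by reflections. Then $u$ has a representative for which there is an $s$-weight $\rho$ with
\[
d(u(y),u(y'))\le d_\rho(y,y'),\qquad \int_{(-1,2)^n}\rho^p\le C\int_{(0,1)^n}|\nabla u|^p.
\]
The constants $A$ and $C$ depend only on $n,p,s$.
\end{lem}
\begin{proof}
By \cite[Chapter~7]{HKST15} and the Vitali--Carath\'eodory theorem, some representative has a periodic lower semicontinuous upper gradient $g$ with $\|g\|_{L^p}\le C\|\nabla u\|_{L^p}$ on a period. Fix $q\in(s,p)$ and put $\rho=(Mg^q)^{1/q}$. Then $\rho\ge g$ everywhere, and $\inf\rho>0$ by periodicity. Condition \eqref{eq:A1} is the theorem of Coifman and Rochberg \cite{CR}. The integral bound is the maximal theorem.
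\end{proof}

\section{Filling spheres in weighted spaces}\label{sec:3}
In this section $l\ge2$ is an integer unless stated otherwise, and $B_R$ is the open ball of radius $R$ about $0\in\R^l$.

\subsection{Expanding small sets}
Let $\mathbb T=\R^l/4\mathbb Z^l$.

\begin{lem}\label{lem:div}
There is $C_0=C_0(l)$ with the following property. If $U\subset\mathbb T$ is measurable and $|U|\le|\mathbb T|/2$, then there is a Lipschitz vector field $v$ on $\mathbb T$ with $\|Dv\|_\infty\le C_0$ and $\dv v=1$ almost everywhere on $U$.
\end{lem}
\begin{proof}
Normalize the measure of $\mathbb T$ to be $1$. The functions $(\dv v)|_U$ with $\|Dv\|_\infty\le C_0$ form a convex, symmetric, weakly compact subset of $L^2(U)$. Suppose that it does not contain $1$. Then there is $\mu\in L^2(\mathbb T)$, vanishing outside $U$, with $\int\mu=1$ and
\[
\Big|\int\mu\,\dv v\Big|\le\|Dv\|_\infty/C_0\qquad\text{for all smooth }v.
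\]
By the Hahn--Banach theorem, $\int\mu\dv v=\int Dv:d\sigma$ for a matrix valued measure $\sigma$ of mass at most $1/C_0$. Testing with $v=\nabla\Delta^{-1}\varphi$ gives
\[
\mu-1=\sum_{i,j}\partial_i\partial_j\Delta^{-1}\sigma_{ij}.
\]
The operators on the right are of weak type $(1,1)$. So the mollifications of $\mu$ satisfy $|\{|\mu_\varepsilon-1|>1/2\}|\le C/C_0$. But $\mu_\varepsilon\to0$ in measure on $\mathbb T\setminus U$, which has measure at least $1/2$. This is impossible for large $C_0$.
\end{proof}

\begin{lem}\label{lem:expand}
Let $J\ge2$, and let $U\subset B_2$ be measurable with $|U|\le1/J$. Then there is an orientation preserving $L(l,J)$-bi-Lipschitz homeomorphism $\psi$ of $\R^l$ with $\det D\psi\ge J$ almost everywhere on $U$ and $|\psi(x)-x|\le C(l)\log J$ for all $x$.
\end{lem}
\begin{proof}
Regard $U_0=U$ as a subset of $\mathbb T$. Let $I$ be a large integer and $\eta=\log(2J)/I$. Given $U_i$, take a field $v_i$ of mean zero from Lemma~\ref{lem:div}, and put $\psi_i=\mathrm{id}+\eta v_i$ and $U_{i+1}=\psi_i(U_i)$.

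On $U_i$ we have $\det D\psi_i=1+\eta+O(\eta^2)$. For large $I$, the Jacobians of the partial compositions are therefore at most $4J$ on $U$. In particular $|U_i|\le4\le|\mathbb T|/2$, so the construction can be continued for $I$ steps. The full composition has Jacobian at least $J$ on $U$. Its bi-Lipschitz constant is at most $(1-C_0\eta)^{-I}\le(2J)^{2C_0}$, and its displacement is at most $CI\eta$. Let $\psi$ be its lift to $\R^l$.
\end{proof}

\subsection{Rearranging holes}
For a ball $H$ and a cube $V$, the \emph{standard map} $\partial H\to\partial V$ is the radial projection, applied after translating the center of $H$ to that of $V$.

\begin{lem}\label{lem:holes}
Let $W=[0,1]^l$ be cut into $N^l$ equal cubes $V$, and let $\psi\colon W\to\R^l$ be an orientation preserving $L$-bi-Lipschitz embedding. Let $B_V$ be open balls of radii $b_V\ge b>0$ whose doubles are disjoint and lie in $\psi(W)$. Then there are open balls $H_V$ of radii at least $b_V/4$, with disjoint closures in the interior of $\psi(W)$, and an $L'$-Lipschitz map
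\[
\theta\colon\psi(W)\setminus\bigcup_VH_V\to\bigcup_V\partial V.
\]
It equals $\psi^{-1}$ on $\psi(\partial W)$ and the standard map onto $\partial V$ on $\partial H_V$. The constant $L'$ depends only on $l,L,N,b$.
\end{lem}
\begin{proof}
Up to translation, the admissible data $(\psi,(B_V))$ form a compact set, with the uniform topology on $\psi$. So it suffices to obtain a uniform bound for all data near a given one.

Let $c_V$ be the center of $V$ and let $B_V'$ be a very small ball about $\psi(c_V)$. The interior of $\psi(W)$ is connected and $l\ge2$. Hence it has a compactly supported diffeomorphism $\chi$ that maps each $B_V$ onto $B_V'$ by a homothety. Let $\Pi\colon W\setminus\{c_V\}_V\to\bigcup_V\partial V$ be the radial projection in each cube.

If $\psi'$ is $L$-bi-Lipschitz and uniformly close to $\psi$, then the support of $\chi$ lies in the interior of $\psi'(W)$, and $\psi'(c_V)\in\frac12B_V'$. Thus $\Pi\circ\psi'^{-1}\circ\chi$ is uniformly Lipschitz on $\psi'(W)\setminus\bigcup_VB_V$ and equals $\psi'^{-1}$ on $\psi'(\partial W)$. It maps $\partial B_V$ to $\partial V$ with degree one.

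By Hopf's theorem this last map is Lipschitz homotopic to the standard one. The homotopies can be chosen uniformly Lipschitz, because the maps lie in a compact family and uniformly close maps into a sphere are joined by a projected linear homotopy. Insert them in $B_V\setminus\frac12B_V$ and put $H_V=\frac12B_V$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weight}}
For $l=1$ the claim holds because $d_\rho$ is a length metric. Let $l\ge2$ and assume the claim for smaller $l$. Constants $C$ depend only on $n,s,A$.

\emph{Step 1: Reduction to smooth weights.} Let $\rho_i^s$ be the mollification of $\min(\rho,i)^s$ at scale $1/i$. Then $\rho_i$ satisfies \eqref{eq:A1} with the same constant, $\rho_i\le C\rho$, and the $\rho_i$ are uniformly bounded below. Also $\liminf\rho_i(y_i)\ge\rho(y)$ whenever $y_i\to y$. By the Arzel\`a--Ascoli theorem and Fatou's lemma, uniformly Lipschitz extensions for the metrics $d_{\rho_i}$ subconverge to a Lipschitz extension for $d_\rho$.

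So we may assume that $\rho$ is smooth, Lipschitz and bounded. Then $Z=(\R^n,d_\rho)$ is bi-Lipschitz to $\R^n$. Hence the optimal constant $\Lambda$ for extensions from $S^{l-1}$ to $B^l$ is finite, and our task is to bound it. After multiplying $\rho$ by a constant, we consider a non-constant $1$-Lipschitz map $f\colon S^{l-1}\to Z$.

\emph{Step 2: A filling with bounded $L^s$ gradient.} Let $\hat\rho(y,r)$ be the minimum of $\rho$ on the closed Euclidean ball of radius $r$ about $y$. Put
\[
h(y,r)=\int_0^r\hat\rho(y,t)\,dt.
\]
From $\hat\rho(y',t)\ge\hat\rho(y,t+|y-y'|)$ we get $h(y',r)\ge h(y,r)-|y-y'|\rho(y)$. Define $r(y,t)$ by $h(y,r(y,t))=t$. Its pointwise Lipschitz constants in $y$ and in $t$ are then at most $\rho(y)/\hat\rho(y,r)$ and $1/\hat\rho(y,r)$ respectively.

Let $R$ be the Euclidean diameter of the image of $f$, and let $y$ lie in this image. A curve from $y$ that leaves the Euclidean ball of radius $R/2$ about $y$ has $\rho$-length at least $h(y,R/2)$. Hence $h(y,R/2)\le2$, and by concavity
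\begin{equation}\label{eq:R}
R\hat\rho(y,R)\le h(y,R)\le4.
\end{equation}
Fix $y_0$ in the image of $f$. For $x=\tau\vartheta$ with $\vartheta\in S^{l-1}$, set
\[
(Y(x),P(x))=\begin{cases}\big(f(\vartheta),\ \min\{R,\ r(f(\vartheta),8(1-\tau))\}\big),&1/2\le\tau\le1,\\ \big(y_0+2\tau(f(\vartheta)-y_0),\ R\big),&0\le\tau\le1/2.\end{cases}
\]
The two formulas agree at $\tau=1/2$ by \eqref{eq:R}. We have $\rho(f)|Df|\le1$ and $\hat\rho(Y,P)\le\rho(f(\vartheta))$. For $\tau\le1/2$ we also have $\hat\rho(Y,R)\le C\hat\rho(y_0,R)$. Together with the bounds for $r$ and \eqref{eq:R}, this gives
\[
\hat\rho(Y,P)\,(|DY|+|DP|)\le C\quad\text{almost everywhere}.
\]
For $a$ in the unit ball of $\R^n$, the Lipschitz map $F=Y+Pa$ extends $f$. By \eqref{eq:A1}, the average of $\rho(F(x))^s$ over $a$ is at most $A\hat\rho(Y(x),P(x))^s$. So for some $a$ the function $G=\rho(F)|DF|$ satisfies $\int_{B_1}G^s\le C$. Extend $F$ to $\R^l$ by $F(x)=f(x/|x|)$ for $|x|\ge1$. There $G\le1$.

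\emph{Step 3: Cutting out the large gradients.} Let $\lambda$ be large, and put $U=\{M(G^s)>\lambda^s\}$ and $E=\R^l\setminus U$. Then $U\subset B_2$ is open, $|U|\le C\lambda^{-s}$, and $F\colon E\to Z$ is $C\lambda$-Lipschitz. The Whitney cubes $W$ of $\dist(\cdot,E)$ satisfy $\fint_WG^s\le C\lambda^s$.

Cut each $W$ into $N^l$ cubes $V$, and put $\lambda_V=\max\{\lambda,(\fint_VG^s)^{1/s}\}$. Then
\begin{equation}\label{eq:sum}
\sum_{V\subset W}\lambda_V^l|V|\le C\lambda^l|W|,\qquad \lambda_V\le CN^{l/s}\lambda.
\end{equation}
Since $s>l$, Morrey's inequality shows that $F(V)$ has $d_\rho$-diameter at most $C\lambda_V\diam V$. By the induction hypothesis and Section~\ref{sec:whitney}, the restriction of $F$ to the vertices extends to a map $F'$ from the $(l-1)$-skeleton to $Z$ that is $C\lambda_V$-Lipschitz on each $\partial V$.

\emph{Step 4: Making room.} Put
\[
J=\lambda^{(l+s)/2},\qquad\Gamma=\lambda^{(s-l)/4l},\qquad b_V=\Gamma\lambda_V\diam V.
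\]
For large $\lambda$ we have $|U|\le1/J$. Let $\psi$ be given by Lemma~\ref{lem:expand}, and let $\Delta=C\log\lambda$ bound its displacement. Then $|\psi(W)|\ge J|W|$. On the other hand \eqref{eq:sum} gives
\[
\sum_{V\subset W}b_V^l\le C\lambda^{-(s-l)/4}J|W|,\qquad \frac{\Gamma\lambda}N\le\frac{b_V}{\diam W}\le C\Gamma\lambda N^{l/s-1}.
\]

If $\lambda$ is large, and then $N=N(\lambda)$ is large, we can place balls of radii $2b_V$ disjointly in $\psi(W)$. Indeed, place them in order of decreasing radius. The forbidden centers lie in the $4b_{V'}$-balls about earlier centers, or in the $2\max_Vb_V$-neighbourhood of $\psi(\partial W)$. Each of these two sets has measure less than $J|W|/2$.

Apply Lemma~\ref{lem:holes} to each $W$, after scaling. We obtain holes $H_V$ and $C(\lambda)$-Lipschitz maps $\theta_W$. On $\partial H_V$, the map $F'\circ\theta_W$ has Lipschitz constant at most $C\lambda_V\diam V/b_V=C/\Gamma$. Hence it has a $C\Lambda/\Gamma$-Lipschitz extension to $H_V$.

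Let $\phi=\psi^{-1}$ on $B_{\Delta+2}$, and interpolate linearly between $\psi^{-1}$ and the identity on $\Delta+2\le|x|\le\Delta+3$. On this shell $|\phi|\ge2$, so $\phi^{-1}(U)=\psi(U)$. Define a map on the closure of $B_{\Delta+3}$ as follows:
\begin{itemize}
\item on $\phi^{-1}(E)$ it is $F\circ\phi$;
\item on $\psi(W)\setminus\bigcup_VH_V$ it is $F'\circ\theta_W$;
\item on the holes it is given by the extensions just chosen.
\end{itemize}
Its values on $\psi(W)$ lie within a fixed multiple of $\diam W$ from $F(W)$, so it is continuous. Considering line segments, we see that its Lipschitz constant is at most $C(\lambda)+C\Lambda/\Gamma$. Its boundary values are $f(x/|x|)$. Rescaling to the unit ball yields
\[
\Lambda\le(\Delta+3)\big(C(\lambda)+C\Lambda/\Gamma\big).
\]
Fix $\lambda$, depending only on $n,s,A$, so large that also $C(\Delta+3)/\Gamma\le1/2$. Since $\Lambda<\infty$, this bounds $\Lambda$.\qed

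\section{Approximation of Sobolev maps}\label{sec:4}
In this section $1<p<n$, $k=\lfloor p\rfloor$ and $l=\lceil p\rceil-1$. We use the following observation. Suppose that $u_i=u$ outside sets $A_i$ with
\begin{equation}\label{eq:lusin}
|A_i|\to0,\qquad\int_{A_i}|\nabla u_i|^p\to0.
\end{equation}
Then $u_i\to u$ in norm. Indeed, $\nabla(\kappa\circ u_i-\kappa\circ u)$ vanishes almost everywhere outside $A_i$, and the Poincar\'e inequality applies to $d(u_i,u)$.

Both \eqref{eq:lusin} and the conclusion of Theorem~\ref{thm:weak} are invariant under bi-Lipschitz changes of the domain. So in Sections~\ref{sec:4.1}--\ref{sec:4.3} we assume $\Omega=(0,1)^n$. We fix a non-constant map $u$ and a weight $\rho$ from Lemma~\ref{lem:weight}, with $l<s<p$.

\subsection{Skeleta and singularities}\label{sec:4.1}
For a cube $W$, let $W^*$ be the concentric ball of radius $20\diam W$, and put $\rho_W=\inf_{W^*}\rho$. Touching cubes of comparable size have comparable $\rho_W$.

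\begin{lem}\label{lem:skeleton}
On the $l$-skeleton of a Whitney complex or a grid, there is a map $v$ into $X$ that is $C\rho_W$-Lipschitz on the part lying in each cube $W$. For $x$ in this part and all $y\in\R^n$,
\begin{equation}\label{eq:close}
d(v(x),u(y))\le C\,(|x-y|+\diam W)\,(\rho_W+\rho(y)).
\end{equation}
\end{lem}
\begin{proof}
For each vertex, choose a cube $W$ containing it, and send the vertex to a point of $W^*$ where $\rho\le2\rho_W$. By \eqref{eq:haj}, the vertices on any cube $W$ are sent to a set of $d_\rho$-diameter at most $C\rho_W\diam W$. Theorem~\ref{thm:weight} extends this to a map from the $l$-skeleton to $(\R^n,d_\rho)$. Let $v$ be its composition with $u$. Then \eqref{eq:close} follows from \eqref{eq:haj}.
\end{proof}

Consider a grid of small mesh $r$. Let $K$ be the box formed by the closed cubes that meet $\overline\Omega$, and let $K^j$ be its $j$-skeleton. Let $K^*$ be the union of those simplices of the barycentric subdivision that are spanned by centers of cells of dimension greater than $k$.

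Let $K'$ be a subcomplex containing $K^k$, and let $v\colon K'\to X$ be Lipschitz. Extend $v$ radially from the boundary of each remaining cell, in order of increasing dimension. The resulting map $w$ is locally Lipschitz outside $K^*$, and $|\nabla w|\le C_w/\dist(\cdot,K^*)$. All the remaining cells have dimension greater than $p$. So polar coordinates give $w\in W^{1,p}$, and for each cube $Q$
\begin{equation}\label{eq:radial}
\int_Q|\nabla w|^p\le C\sum_Fr^{n-\dim F}\int_F|\nabla v|^p.
\end{equation}
The sum is over the faces $F\subset K'$ of $Q$ with $\dim F\ge k$, and the gradients on the right are tangential.

\begin{lem}\label{lem:remove}
If $\pi_k^{\Lip}(X)=0$, then $w$ can be approximated by Lipschitz maps $K\to X$ in the sense of \eqref{eq:lusin}.
\end{lem}
\begin{proof}
By assumption, $w|_{K^k}$ has a Lipschitz extension to $K^{k+1}$. Since $K$ is contractible, the inclusion $K^k\to K^{k+1}$ is null-homotopic by a piecewise linear homotopy. So there is a Lipschitz homotopy $H\colon K^k\times[0,1]\to X$ from a constant to $w|_{K^k}$.

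In each simplex of the barycentric subdivision, write $x=(1-t)a+tb$ with $a\in K^*$ and $b\in K^k$. The function $t$ is Lipschitz and comparable to $\dist(\cdot,K^*)$. For $t\le1/2$ we have $|Da|\le C$ and $|Db|\le C/t$, where constants may now depend on $r$ and $w$. For small $\delta$ put
\[
w_\delta(x)=\begin{cases}w(x),&t\ge3\delta,\\ w((1-t')a+t'b),&2\delta\le t\le3\delta,\\ H(b,\max\{0,t/\delta-1\}),&t\le2\delta.\end{cases}
\]
Here $\log t'$ is the affine function of $t$ with $t'=1$ at $t=2\delta$ and $t'=3\delta$ at $t=3\delta$.

The point $(1-t')a+t'b$ depends on $x$ with derivative at most $C+Ct'\delta^{-1}|\log\delta|$. At that point $|\nabla w|\le C/t'$, and $t'\ge3\delta$. Hence $w_\delta$ is Lipschitz, with $|\nabla w_\delta|\le C\delta^{-1}|\log\delta|$ on $\{t\le3\delta\}$. This set has measure at most $C\delta^{k+1}$, and $p<k+1$.
\end{proof}

\subsection{Approximation with bounded energy}
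\begin{proof}[Proof of the first part of Theorem~\ref{thm:weak}]
Here $l=k$. Apply Lemma~\ref{lem:skeleton} to the grid, and let $w$ be the radial extension from $K'=K^k$. By \eqref{eq:radial},
\[
\int_Q|\nabla w|^p\le C\rho_Q^p|Q|\le C\int_Q\rho^p.
\]
The values of $w$ on $Q$ are values of $v$ on $Q\cap K^k$. So \eqref{eq:close} gives $d(w,u)\le Cr\rho$ almost everywhere. Now apply Lemma~\ref{lem:remove} and let $r\to0$.
\end{proof}

\subsection{Approximation in norm}\label{sec:4.3}
\begin{proof}[Proof of Theorem~\ref{thm:norm}(i)]
Let $\varepsilon>0$ be a small constant, fixed below. For large $\lambda$ put
\[
r=\varepsilon/\lambda,\qquad E=\{\rho\le\lambda\},\qquad\omega=\rho^p\mathbf 1_{\R^n\setminus E},\qquad\tau=\int_{(-1,2)^n}\omega.
\]
Then $\tau\to0$ as $\lambda\to\infty$. By Fubini's theorem, we can translate the grid of mesh $r$ so that its skeleta $S^j$ satisfy
\begin{equation}\label{eq:generic}
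\sum_{j\ge k}r^{n-j}\int_{S^j\cap(-1,2)^n}\omega\,d\mathcal H^j\le C\tau.
\end{equation}
Call a cube $Q$ of $K$ \emph{good} if the integral of $\omega$ over the part of $S^k$ within distance $100nr$ of $Q$ is at most $\varepsilon^pr^{k-p}$. Otherwise call it \emph{bad}. By \eqref{eq:generic}, the bad cubes have total volume at most $C\tau\lambda^{-p}$. Let $K'$ be the union of $K^k$ and the good cubes.

For $0<r'\le r$, consider the Whitney complex of
\[
\ell=\min\{\dist(\cdot,E),\ r'+\dist(\cdot,S^k)\}.
\]
Its cubes tile $\R^n\setminus E$ and have diameter at most $Cr$. We claim that, if $r'$ is small, every Whitney cube $W$ that meets $K'$ satisfies
\begin{equation}\label{eq:small}
\rho_W\diam W\le C\varepsilon,\qquad \rho_W\le\max\{\lambda,C\varepsilon/r'\},
\end{equation}
with $C$ independent of $\varepsilon$.

If $W^*$ meets $E$, then $\rho_W\le\lambda$ and the claim follows. Otherwise $\ell=r'+\dist(\cdot,S^k)$ on $W$. Then $\diam W\ge r'/10$ and $\mathcal H^k(W^*\cap S^k)\ge c(\diam W)^k$, so
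\[
(\rho_W\diam W)^p\le C(\diam W)^{p-k}\int_{W^*\cap S^k}\omega\,d\mathcal H^k.
\]
If $W$ meets a good cube, the right side is at most $C\varepsilon^p$, since $p\ge k$. If $W$ meets $K^k$, then $\diam W\le r'$. In this case the same bound holds for small $r'$, by absolute continuity of the integral. This proves \eqref{eq:small}.

Take $v$ from Lemma~\ref{lem:skeleton}. By assumption $X$ fills small $j$-spheres for $l\le j\le n-1$. So if $\varepsilon$ is small enough, $v$ extends to all Whitney cubes that meet $K'$. It is $C\rho_W$-Lipschitz on each such cube $W$, and \eqref{eq:close} remains valid there. Put $v=u$ on $E$.

By \eqref{eq:haj}, $u|_E$ is $C\lambda$-Lipschitz. For $x\in W$ and $y\in E$ we have $\diam W\le|x-y|$. Hence \eqref{eq:close} and \eqref{eq:small} show that $v$ is Lipschitz on $K'$. On every face of $K'$, its tangential gradient is at most $C\lambda$ almost everywhere on $E$, and at most $C\rho$ outside $E$. Thus
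\[
|\nabla v|^p\le C\lambda^p+C\omega.
\]

Let $w$ be the radial extension of $v|_{K'}$. It equals $u$ outside the set $A$ formed by $K\setminus E$ and the bad cubes, and $|A|\le C\tau\lambda^{-p}$. The energy of $w$ on the part of $A$ in the good cubes is at most $C\tau$. By \eqref{eq:radial} and \eqref{eq:generic}, its energy on the bad cubes is at most $C\lambda^p|A|+C\tau\le C\tau$. Letting $\lambda\to\infty$ and using Lemma~\ref{lem:remove}, we obtain \eqref{eq:lusin}.
\end{proof}

\subsection{Necessity}
\begin{proof}[Proof of Theorem~\ref{thm:norm}(ii) and of the second part of Theorem~\ref{thm:weak}]
Assume $0\in\Omega$, and let $f\colon S^k\to X$ be Lipschitz. Write $x=(x',x'')$ with $x'\in\R^{k+1}$. Since $p<k+1$, the map $u(x)=f(x'/|x'|)$ lies in $W^{1,p}_*(\Omega;X)$. Let $u_i$ be Lipschitz approximations of $u$, in either sense.

By Fubini's theorem and Fatou's lemma, we can choose a subsequence and a sphere $\{|x'|=t,\ x''=c\}\subset\Omega$ with the following property. The restrictions $f_i$ of $u_i$ converge to $f$ in $L^1$, and the functions $|\nabla f_i|^k$ are equi-integrable. For norm convergence, equi-integrability follows from strong convergence on the sphere. For Theorem~\ref{thm:weak}, it follows from the energy bound and $p>k$. Each $f_i$ extends to a Lipschitz map of the ball. So it suffices to find a Lipschitz homotopy from $f_i$ to $f$ for large $i$.

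Let $\ell$ be $\delta$ times the distance to the complement of the annulus $\{1<|x|<2\}\subset\R^{k+1}$, and consider its Whitney complex. For a vertex $a$, let $B_a\subset S^k$ be the ball of radius $\ell(a)$ about $a/|a|$. Put $h=f_i$ if $|a|<3/2$, and $h=f$ otherwise. By the Poincar\'e inequality there is $z_a\in h(B_a)$ with
\[
\fint_{B_a}d(h,z_a)\le C\Big(\int_{B_a}|\nabla h|^k\Big)^{1/k}.
\]
For vertices $a,a'$ of the same cube, the Poincar\'e inequality also gives
\[
d(z_a,z_{a'})\le C\Big(\int_{CB_a}|\nabla f_i|^k+|\nabla f|^k\Big)^{1/k}+C\delta^{-k}\|d(f_i,f)\|_{L^1}.
\]
This is as small as we like if we choose first $\delta$ small and then $i$ large. So $a\mapsto z_a$ extends to the annulus by fillings of small spheres. Near the two boundary spheres $d(z_a,z_{a'})\le C_i\,\ell(a)$, because $f_i$ and $f$ are Lipschitz. Hence the extension is Lipschitz, with boundary values $f_i$ and $f$.
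\end{proof}

\section{Maps into Heisenberg groups}\label{sec:5}
We use the model $\HH^m=\R^m\times\R^m\times\R$ with horizontal distribution $dz=y\cdot dx$, and we write $\pi(x,y,z)=(x,y)$. The length of a horizontal curve is the Euclidean length of its image under $\pi$. The distance between $(x,y,z)$ and $(x',y',z')$ is comparable to
\[
|x'-x|+|y'-y|+|z'-z-y\cdot(x'-x)|^{1/2}.
\]

\subsection{Failure of density}
Let $n>m$ and $1\le p<m+1$. After scaling we may assume $[0,1]^n\subset\Omega$. Let $\mathcal C\subset[0,1]$ be compact, nowhere dense and of positive measure. For $t\in\mathcal C$, let $c(t)$ be the sum of $|I|^2$ over the bounded complementary intervals $I$ to the left of $t$. Then
\[
0<c(t')-c(t)\le(t'-t)^2\qquad\text{for }t<t'\text{ in }\mathcal C.
\]
On $P=[0,1]^m\times\mathcal C\times[0,1]^{n-m-1}$ define
\[
u(x,t,t'')=\big(x,\ c(t)e_1,\ c(t)x_1\big).
\]
By the formula for the distance, $u\colon P\to\HH^m$ is Lipschitz. A theorem of Zimmerman \cite{Zim} states that every Lipschitz map from a compact subset of $\Omega$ to $\HH^m$ extends to a $W^{1,p}$ map on $\Omega$ when $p<m+1$. We denote such an extension by $u$ as well.

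\begin{lem}\label{lem:nolusin}
If $v\colon\Omega\to\HH^m$ is Lipschitz, then $\pi\circ v\neq\pi\circ u$ almost everywhere on $P$.
\end{lem}
\begin{proof}
By Fubini's theorem we may assume $n=m+1$. Write $\pi\circ v=(\xi,\eta)$. Differentiating the contact equation gives $\sum_i d\xi_i\wedge d\eta_i=0$. Hence $D(\pi\circ v)$ has rank at most $m$ almost everywhere. Constants below may depend on $v$.

Suppose that $A=\{\pi\circ v=\pi\circ u\}\cap P$ has positive measure. Given $\varepsilon>0$, choose a cube $B\times I\subset(0,1)^m\times(0,1)$, of side $r$, in which the complement of $A$ has relative measure less than $\varepsilon$. The Lipschitz map $\xi-x$ vanishes on $A$. So $|\xi-x|\le C\varepsilon^{1/(m+1)}r$ on the whole cube. Moreover there are $t_1<t_2$ in $I\cap\mathcal C$ whose slices satisfy $|B\setminus A_{t_i}|\le2\varepsilon|B|$.

Choose smooth functions $\chi,\zeta$ with values in $[0,1]$ such that
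\[
\operatorname{supp}\chi\subset\tfrac12B,\qquad\int\chi\ge4^{-m}|B|,\qquad\zeta(c(t_1))=1,\qquad\zeta(c(t_2))=0.
\]
Let $\alpha=\chi(x)\zeta(y_1)\,dx_1\wedge\dots\wedge dx_m$. The pullback of $d\alpha$ under $\pi\circ v$ vanishes by the rank bound. For small $\varepsilon$, the pullback of $\alpha$ vanishes near $\partial B\times I$. By Stokes' theorem, the integrals of $(\pi\circ v)^*\alpha$ over $B\times\{t_1\}$ and $B\times\{t_2\}$ agree.

However, $D_x\xi$ is the identity almost everywhere on $A_{t_i}$. So the first integral is at least $(4^{-m}-C\varepsilon)|B|$, and the second is at most $C\varepsilon|B|$. This is a contradiction for small $\varepsilon$.
\end{proof}

\begin{lem}\label{lem:kur}
If $v\colon\Omega\to\HH^m$ is Lipschitz, then $\|\partial_1(\kappa\circ u-\kappa\circ v)\|\ge1$ almost everywhere on $P$.
\end{lem}
\begin{proof}
Let $\gamma$ and $\sigma$ be the restrictions of $u$ and $v$ to a segment in $P$ parallel to the $x_1$-axis. Then $\gamma$ is a unit speed geodesic. Put $\beta=\kappa\circ\gamma-\kappa\circ\sigma$. For almost every parameter, which we take to be $0$, the following hold:
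\begin{itemize}
\item $\|\beta'(0)\|=\lim_{h\to0}\|\beta(h)-\beta(0)\|/|h|$, by \cite[Section~2.3]{CE};
\item $\sigma$ is differentiable at $0$ in the Euclidean sense;
\item $\pi(\sigma(0))\ne\pi(\gamma(0))$, by Lemma~\ref{lem:nolusin} (on almost every such segment).
\end{itemize}
The coordinates of $\kappa$ are, up to constants, the distances from a dense set of points. Letting these points tend to $z=\gamma(0)$, we obtain
\[
\|\beta(h)-\beta(0)\|\ge|h|-\big(d(\sigma(h),z)-d(\sigma(0),z)\big).
\]
The function $d(\cdot,z)$ is smooth outside $\pi^{-1}(\pi(z))$; see \cite{HZ}. So the bracket equals $bh+o(h)$ for some $b\in\R$. Let $h\to0$ from the side on which $bh\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heis}(i)]
By Lemma~\ref{lem:kur}, the distance from $u$ to every Lipschitz map is at least $|P|^{1/p}>0$.
\end{proof}

\subsection{The first Heisenberg group}
Let $p\ge2$ and $\Omega=(0,1)^n$. Let $u\in W^{1,p}_*(\Omega;\HH^1)$ be non-constant, and take $\rho$ from Lemma~\ref{lem:weight} for some $s\in(1,p)$. Let $Z$ be the set of points at finite $d_\rho$-distance from $\{\rho<\infty\}$. It has full measure, and $d_\rho$ is finite on it by \eqref{eq:haj}.

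\begin{prop}\label{prop:tree}
There are a complete metric tree $T$ and $1$-Lipschitz maps $\iota\colon(Z,d_\rho)\to T$ and $\bar u\colon T\to\HH^1$ with $u=\bar u\circ\iota$ on $Z$.
\end{prop}
\begin{proof}
For $y,y'\in Z$, let $D(y,y')$ be the infimum of the lengths of $u\circ\gamma$ over all curves $\gamma$ of finite $\rho$-length from $y$ to $y'$. Let $T_0$ be the metric quotient of $(Z,D)$, with projection $\iota$. It is a length space, and $u$ factors through it by $1$-Lipschitz maps. We claim that
\begin{equation}\label{eq:loop}
\int_c\varphi_1\,d\varphi_2=0
\end{equation}
for every rectifiable loop $c$ in $T_0$ and all bounded Lipschitz functions $\varphi_1,\varphi_2$ on $T_0$.

Put $\phi_j=\varphi_j\circ\iota$. By \eqref{eq:haj} these functions lie in $W^{1,2}_{\mathrm{loc}}(\R^n)$. For each direction $e$ we have $|\partial_e\phi_j|\le C|\partial_e(\pi\circ u)|$ almost everywhere. The map $u$ is Lipschitz on each set $\{\rho\le\lambda\}$, and $\HH^1$ is purely $2$-unrectifiable \cite{AK}. So $D(\pi\circ u)$ has rank at most one almost everywhere. Hence $d\phi_1\wedge d\phi_2=0$, and the form $\phi_1d\phi_2$ is closed.

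Let $f$ be a non-constant loop of finite $\rho$-length, parametrized by $\rho$-length. Mollification shows that $\int_{f+a}\phi_1d\phi_2=0$ for almost every $a\in\R^n$. By \eqref{eq:A1} and \eqref{eq:haj}, for almost every $t$,
\[
\fint_{|a|<\varepsilon}\big(\rho(f(t)+a)|f'(t)|\big)^s\,da\le A,\qquad
\fint_{|a|<\varepsilon}|\phi_j(f(t)+a)-\phi_j(f(t))|\,da\le C\varepsilon\rho(f(t)).
\]
So along a suitable sequence $a_i\to0$, the functions $\phi_j(f+a_i)$ are bounded in $W^{1,s}$ and converge to $\phi_j(f)$ in $L^1$. They then converge uniformly and have bounded variation. This proves \eqref{eq:loop} for $c=\iota\circ f$. By the definition of $D$, every rectifiable loop in $T_0$ is a uniform limit of such loops with bounded lengths. So \eqref{eq:loop} holds in general.

Suppose that $T_0$ contains a rectifiable Jordan curve $c$. Choose $\varphi_2$ non-constant on $c$. Lipschitz functions are dense among the continuous functions on $c$, so some $\varphi_1$ violates \eqref{eq:loop}. Thus $T_0$ is a length space without rectifiable Jordan curves. Any two of its points are therefore joined by a unique rectifiable arc. This arc is a geodesic, and geodesic triangles are tripods. Let $T$ be the completion of the tree $T_0$.
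\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heis}(ii)]
The case $p<2$ is contained in part (i). Let $p\ge2$. As in Section~\ref{sec:4} we may assume $\Omega=(0,1)^n$. By \eqref{eq:haj}, the map $\iota$ is $C\lambda$-Lipschitz on $\{\rho\le\lambda\}$. Complete metric trees are injective metric spaces, so this restriction has a $C\lambda$-Lipschitz extension $\iota_\lambda\colon\R^n\to T$. The Lipschitz map $\bar u\circ\iota_\lambda$ agrees with $u$ outside $\{\rho>\lambda\}$. Its energy on this set is at most $C\lambda^p|\{\rho>\lambda\}\cap\Omega|$, which tends to $0$. Thus \eqref{eq:lusin} holds.
\end{proof}

\end{document}
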